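# The exact order of the remainder in Maucourant's limit theorem for $SL_n(\mathbb Z)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge5$, the number of matrices in $SL_n(\mathbb Z)$ of Frobenius norm at most $T$ is $c_nT^{n^2-n}+O(T^{n^2-n-2})$. This remainder is best possible. Moreover, Maucourant's homogeneous limit measure already governs the matrices on each single sphere $\|\gamma\|^2=N$. For large $n$, both asymptotic formulas extend to all positive nonsingular integral forms of a given degree.

## 1. Introduction

Let $G=SL_n(\mathbb R)$, $\Gamma=SL_n(\mathbb Z)$, $K=SO(n)$ and $d=n(n-1)$. Normalize Haar measure so that $\Gamma$ has covolume $1$, and write $\|\cdot\|$ for the Frobenius norm.

### Known results

Maucourant [M, Theorems 1 and 2] proved that irreducible lattices in semisimple linear groups have a homogeneous limit when seen from far away. For $\Gamma$, his theorem gives a measure $\mu_\infty$ on $M_n(\mathbb R)$, homogeneous of degree $d$, such that
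$$T^{-d}\sum_{\gamma\in\Gamma}f(\gamma/T)\longrightarrow\int f\,d\mu_\infty\qquad(f\in C_c(M_n(\mathbb R))).$$
Its quantitative form [M, Theorem 4 and Proposition 4.1] counts $\Gamma$ in a ball of radius $T$, for any norm, with remainder $O(T^{d-\delta+\varepsilon})$. The saving $\delta$ is about $1/(6n)$. For general norms, the savings known to me ([M], [GN]) tend to $0$ as $n\to\infty$.

More is known for the norms $\|z^{-1}\gamma w\|$ with $z,w\in G$.

| Source | Saving $\delta$ |
|---|---|
| Duke–Rudnick–Sarnak [DRS] | $1/(n+1)$ |
| Gorodnik–Nevo–Yehoshua [GNY] | about $2/n$ |
| Blomer–Lutsko [BL], all $z,w$ | $1$ for $n=3$, $\ 6/5$ for $n=4$, and $1+1/\sqrt2+O(1/n)$ |
| Blomer–Lutsko [BL], on average over $z=w$ | $2+O(1/n)$ |
| Chatzakos–Dimakis–Katsivelos [CDK], each $w$ and almost every $z$ | $\min(n/2,2)$ |

The last result does not apply to any prescribed pair $(z,w)$. The same paper shows that the remainder at $z=w=1$ is $\Omega(T^{d-2})$.

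### New results

Let $F$ be a real form of degree $k$ on $M_n(\mathbb R)$ that is positive away from $0$. Call $F$ *nonsingular* if $\nabla F$ has no nonzero complex zero. We consider three cases, in which $n_0(k)$ is a sufficiently large constant depending only on $k$.

* **(A)** $n\ge5$, $k=2$ and $F(x)=\operatorname{tr}(PxRx^\top)$, where $P,R$ are positive definite symmetric integer matrices.
* **(B)** $n\ge n_0(k)$, and $F$ is nonsingular with integer coefficients.
* **(C)** $n\ge n_0(k)$, and $F$ is nonsingular with real coefficients.

Up to scaling, (A) contains $\|z^{-1}xw\|^2$ for all $z,w\in SL_n(\mathbb Q)$. Case (B) contains all rational Euclidean norms and the $\ell^k$ norms for even $k$.

**Theorem 1 (optimal remainder).** *In cases (A) and (B),*
$$\#\{\gamma\in\Gamma:F(\gamma)\le T^k\}=\mu_\infty\{F\le1\}\,T^d+O(T^{d-k}),$$
*and the remainder is not $o(T^{d-k})$. In case (B), for every $f\in C_c^\infty(M_n(\mathbb R))$,*
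$$\sum_{F(\gamma)\le T^k}f(\gamma/T)=T^d\int_{F\le1}f\,d\mu_\infty+O(T^{d-k}).\tag{1.1}$$

By homogeneity, there is a finite measure $\mu_F$ on $\{F=1\}$ such that
$$\int f\,d\mu_\infty=\int_0^\infty\rho_f(y)\,dy,\qquad \rho_f(y)=y^{d/k-1}\int f(y^{1/k}x)\,d\mu_F(x).$$

**Theorem 2 (a single sphere).** *In cases (A) and (B), there is $\eta>0$ such that, for $f\in C_c^\infty(M_n(\mathbb R))$ and integers $N\ge1$,*
$$N^{1-d/k}\sum_{F(\gamma)=N}f(N^{-1/k}\gamma)=\mathfrak S(N)\int f\,d\mu_F+O(N^{-\eta}).$$
*Here $\mathfrak S(N)=\prod_p\mathfrak S_p(N)$, and $\mathfrak S_p(N)$ is the density of $F=N$ on $SL_n(\mathbb Z_p)$. For $F=\|\cdot\|^2$ and $n\ge5$, we have $\mathfrak S(N)\asymp1$. Thus the sets $\{\gamma/\sqrt N:\|\gamma\|^2=N\}$ equidistribute for the normalized measure $\mu_F$ as $N\to\infty$ through all integers.*

**Theorem 3 (real forms).** *In case (C), formula (1.1) holds with remainder $O(T^{d-k+C_k/n})$, where $C_k=k^22^{2k+5}$.*

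Theorem 3 gives the pointwise saving $2-O(1/n)$ for every Euclidean norm. For large $n$ it therefore improves [BL] at every pair $(z,w)$.

These results concern the standard representation and the lattice $SL_n(\mathbb Z)$. I obtain no improvement for $n=3,4$, and I have not optimized $n_0(k)$ or $C_k$.

### Method

We use the circle method on $\Gamma$. Proposition 3.1 turns a smooth sum over all of $\Gamma$ into bilinear sums over products $xy$, with only logarithmic loss. The bilinear sums are estimated by deleting a column of $x$ and a row of $y$.

The use of matrix products to create bilinear structure in the circle method comes from Bourgain and Kontorovich [BK]. Lemma 4.2 is in the spirit of the double large sieve of Bombieri and Iwaniec. Frequencies near $0$ are treated by the spectral method of [BL] in case (A), and by mixing as in [M] otherwise.

### Notation

Let $T\ge2$, $U=T^{1/2}$ and $e(t)=e^{2\pi it}$. Write $\|t\|_{\mathbb Z}$ for the distance from $t$ to $\mathbb Z$. Implied constants may depend on $n,F,f,\varepsilon$. For $f\in C_c^\infty(M_n(\mathbb R))$, put
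$$S(\alpha)=\sum_{\gamma\in\Gamma}f(\gamma/T)e(\alpha F(\gamma)),\qquad I(\alpha)=T^d\int f\,e(\alpha T^kF)\,d\mu_\infty .$$

In cases (A) and (B), let $H=H(\alpha)=\min_{q\ge1}(q+T^k\|q\alpha\|_{\mathbb Z})$. Take a minimizing $q$ and an integer $a$ nearest to $q\alpha$, and write
$$\alpha=a/q+\beta,\qquad\lambda=1+T^k|\beta|,\qquad H=q\lambda .$$
Then $(a,q)=1$, and $H\le2U^k$ by Dirichlet's theorem. In case (C) we always take $a=0$, $q=1$ and $H=\lambda$.

## 2. Smooth sums

Write $g\in G$ as $g=ot$, with $o\in K$ and $t$ upper triangular with positive diagonal. In these coordinates Haar measure is
$$dg=c\,do\prod_{j<n}t_{jj}^{\,n-j-1}dt_{jj}\prod_{i<j}dt_{ij}.\tag{2.1}$$
Rescaling by $T$ multiplies this measure by $T^d$ and makes $t_{nn}=T^{-n}/\prod_{j<n}t_{jj}$. Hence $\mu_\infty$ is given by (2.1) with $t_{nn}=0$. Using $\min(1,t_{nn})\le t_{nn}^{1-\varepsilon}$, we obtain, for $\varphi$ supported in a fixed ball,
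$$\int_G\varphi(g/T)\,dg=T^d\int\varphi\,d\mu_\infty+O\big(\|\varphi\|_{C^1}T^{d-n+\varepsilon}\big).\tag{2.2}$$

Let $\Gamma_q$ be the principal congruence subgroup of level $q$.

**Lemma 2.1.** *For smooth $\varphi$ supported in a fixed ball, uniformly in $q\ge1$ and $\gamma_0\in\Gamma$,*
$$\sum_{\gamma\in\Gamma_q\gamma_0}\varphi(\gamma/T)=\frac{T^d}{[\Gamma:\Gamma_q]}\int\varphi\,d\mu_\infty+O\big(\|\varphi\|_{C^{4n^2}}T^{d-n/2+\varepsilon}\big).$$

*Proof.* Let $\sigma_1\ge\dots\ge\sigma_n$ be the singular values of $g$, and put
$$\Xi(g)=\prod_{j\le n/2}(\sigma_j/\sigma_{n+1-j})^{-1/2+\varepsilon}.$$
We use Oh's bound [O] in the Katok–Spatzier form stated in [M, Theorem 6]. It gives $\langle\pi(g)v,u\rangle\ll\Xi(g)$, uniformly over unitary representations $\pi$ of $G$ without invariant vectors, whenever the $K$-derivatives of $u,v$ of order at most $n^2$ have bounded norm.

With respect to $\prod_{j<n}d\sigma_j/\sigma_j$, the radial density of Haar measure is $\ll\prod_{i<j}\sigma_i/\sigma_j$. The product of this with $\Xi$ is a monomial in $\sigma_1,\dots,\sigma_{n-1}$ whose exponents are positive and sum to $d-n/2+O(\varepsilon)$. Thus $\int_{\|g\|\ll T}\Xi\ll T^{d-n/2+O(\varepsilon)}$.

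Put $\Phi(g)=\varphi(g/T)$ and
$$\mathcal K_\Phi(z,w)=\sum_{\gamma\in\Gamma_q}\Phi(z^{-1}\gamma\gamma_0w)-[\Gamma:\Gamma_q]^{-1}\int_G\Phi .$$
Let $u,v\in C^{n^2}(G)$ be fixed and supported in a small neighbourhood of $1$. Unfolding gives
$$\iint\mathcal K_\Phi(z,w)\overline{u(z)}v(w)\,dz\,dw=\int_G\Phi(g)\langle\pi(g)\tilde v,\tilde u\rangle\,dg\ll\|\Phi\|_\infty T^{d-n/2+\varepsilon}.$$
Here $\tilde u,\tilde v$ are the mean-zero parts of the periodizations of $u$ and $v(\gamma_0^{-1}\cdot)$ in $L^2(\Gamma_q\backslash G)$. Their Sobolev norms are bounded independently of $q$ and $\gamma_0$.

In a chart about $1$, cut off the fundamental solution of $\Delta^{n^2}$, where $\Delta$ is the Euclidean Laplacian. This expresses the Dirac mass at $1$ as $\Delta^{n^2}u_1+u_2$, with $u_1,u_2\in C^{n^2}$ of small support. Integrating by parts, $\mathcal K_\Phi(1,1)$ becomes a bounded number of integrals as above, with $\Phi$ replaced by left and right Lie derivatives of total order at most $4n^2$. These derivatives are $\ll\|\varphi\|_{C^{4n^2}}$. Now apply (2.2). ∎

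For integral $F$, let $\mathfrak s(a/q)$ be the average of $e(aF/q)$ over $SL_n(\mathbb Z/q\mathbb Z)$. Summing Lemma 2.1 over cosets gives, for any $a,q,\beta$ and $\lambda=1+T^k|\beta|$,
$$S(a/q+\beta)=\mathfrak s(a/q)I(\beta)+O\big((q\lambda)^{4n^2}T^{d-n/2+\varepsilon}\big).\tag{2.3}$$
With $a=0$, $q=1$ and $\mathfrak s=1$, this also holds in case (C).

We have $I(\beta)=T^d\int_0^\infty\rho_f(y)e(\beta T^ky)\,dy$ and $\rho_f^{(j)}(y)\ll y^{d/k-1-j}$. Integration by parts gives
$$I(\beta)\ll T^d(1+T^k|\beta|)^{-j}\qquad(j\in\mathbb Z,\ 0\le j\le d/k-1).\tag{2.4}$$

## 3. Factorization

For $s=\operatorname{diag}(s_1,\dots,s_n)\in G$ with $s_1\ge\dots\ge s_n>0$, put
$$\delta(s)=\prod_{i<j}\frac{s_j}{s_i},\qquad X_j=\frac{CU}{s_j},\qquad Y_j=CUs_j,$$
where $C=C(n,f)$ is a large constant. Let $\mathcal X$ be the set of $x\in\Gamma$ whose $j$-th column has length at most $X_j$ for every $j$. Let $\mathcal Y$ be the set of $y\in\Gamma$ whose $j$-th row has length at most $Y_j$ for every $j$. For $\phi:\Gamma\to\mathbb C$, define
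$$\mathcal B_s(\phi)=\sup_{|c_x|,|c'_y|\le1}\Big|\sum_{x\in\mathcal X}\sum_{y\in\mathcal Y}c_xc'_y\,\phi(xy)\Big|.$$

**Proposition 3.1.** *Uniformly in $\phi$,*
$$\sum_{\gamma\in\Gamma}f(\gamma/T)\phi(\gamma)\ll(\log T)^{2n}\sup_s\,\delta(s)\mathcal B_s(\phi).$$

*Proof.* Call a function $W$ on $G$ *tame* if $\mathcal D\mathcal D'W\ll1$, uniformly in all parameters, for every fixed right-invariant differential operator $\mathcal D$ and left-invariant differential operator $\mathcal D'$. Equivalently, $(p,p')\mapsto W(pgp')$ has bounded derivatives on compact sets, uniformly in $g\in G$.

The function $f(g/T)$ is tame. So is $\chi(\log\|\wedge^jg\|-c)$ for fixed $\chi\in C_c^\infty(\mathbb R)$, uniformly in $c$. Indeed, $\log\|\wedge^j(pgp')\|-\log\|\wedge^jg\|$ is a smooth function of $p$, $p'$ and the unit vector $\wedge^jg/\|\wedge^jg\|$.

*Step 1: localization.* Apply a smooth partition of unity at unit scale to each of the quantities $\log\|\wedge^jg\|$, $1\le j<n$. This splits $f(g/T)$ into $O((\log T)^{n-1})$ tame functions. Fix one of them, $W$.

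Since $\|\wedge^jg\|\asymp\sigma_1\cdots\sigma_j$, there is $b=\operatorname{diag}(b_1,\dots,b_n)\in G$, with $U\gg b_1\ge\dots\ge b_n>0$, such that $\sigma_j(g)\asymp b_j^2$ on $\operatorname{supp}W$. Put
$$\Phi(g)=\prod_{j<n}\chi_1\Big(\log\frac{\|\wedge^jg\|}{b_1\cdots b_j}\Big),\qquad\Omega(g)=\int_G\Phi(g_1)\Phi(g_1^{-1}g)\,dg_1,$$
where $0\le\chi_1\in C_c^\infty(\mathbb R)$ equals $1$ on a sufficiently long fixed interval about $0$. Then $\Phi$ is tame and is supported in $\mathcal Cb\,\mathcal C$ for a fixed compact set $\mathcal C\subset G$.

We have $\Omega\gg1$ on $\operatorname{supp}W$. Indeed, if $g=o\sigma o'$ is a singular value decomposition, the integrand equals $1$ at $g_1=obh$ for all $h$ in a fixed neighbourhood of $1$.

*Step 2: a decomposition of $bhb$.* Suppose $h\in G$ is bounded and
$$\|\wedge^j(bhb)\|\gg(b_1\cdots b_j)^2\qquad(1\le j<n).\tag{3.1}$$
The top left entry of $\wedge^j(bhb)/(b_1\cdots b_j)^2$ is the leading $j\times j$ minor $m_j(h)$. All its other entries are $O(b_{j+1}/b_j)$. Hence there is a constant $C_1$ such that $|m_j(h)|\gg1$ whenever $b_j/b_{j+1}\ge C_1$.

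Cut matrices into blocks at these indices $j$. Block Gaussian elimination gives $h=h_-h_+$, with $h_-$ block lower triangular and $h_+$ block upper unipotent. The entries of $h_\pm$ are polynomials in the entries of $h$ and the reciprocals of these minors. We have
$$bhb=(bh_-b^{-1})\,b^2\,(b^{-1}h_+b).\tag{3.2}$$
The two conjugations multiply each nonzero entry by at most $C_1^n$. Therefore $h_\pm$, $bh_-b^{-1}$ and $b^{-1}h_+b$ are smooth $G$-valued functions near the given $h$. They and their derivatives are bounded at $h$, uniformly in $b$.

*Step 3: the function $W_1=W/\Omega$, extended by zero, is tame.* We have $\Omega(pgp')=\int\Phi(pg_1)\Phi(g_1^{-1}gp')\,dg_1$. So it suffices to show, for $g\in\operatorname{supp}W$, that the set
$$E_g=\{g_1\in\operatorname{supp}\Phi:g_1^{-1}g\in\operatorname{supp}\Phi\}$$
has bounded measure.

Fix a representation $g=p_0b^2p_0'$ with $p_0,p_0'$ bounded. For $g_1\in E_g$, write $g_1=p_1bp_2$ and $g_1^{-1}g=p_3bp_4$ with $p_i\in\mathcal C$. Then $h=p_2p_3$ satisfies (3.1). By (3.2), $g=pb^2p'$ with $p=p_1bh_-b^{-1}$ and $p'$ bounded.

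Put $r=p_0^{-1}p$. Both $r$ and $b^{-2}rb^2=p_0'p'^{-1}$ are bounded. Since $(b^{-1}rb)_{ij}^2=r_{ij}(b^{-2}rb^2)_{ij}$, the matrix $b^{-1}rb$ is bounded too. Hence
$$g_1=p_0b\,(b^{-1}rb)\,h_-^{-1}p_2$$
lies in the translate by $p_0b$ of a fixed compact set, as required.

*Step 4: separation of variables.* The function
$$(p_1,p_2,p_3,p_4)\mapsto W_1(p_1bp_2p_3bp_4)$$
has uniformly bounded derivatives on every compact subset of $G^4$. At points of its support this follows from Steps 2 and 3, and elsewhere the derivatives vanish.

Extend it from a neighbourhood of $\mathcal C^4$ to a compactly supported function on $M_n(\mathbb R)^4$, using $p\mapsto(\det p)^{-1/n}p$ and a fixed cutoff. Expand the result in a Fourier series on a large cube. Choosing one representation in $\mathcal Cb\,\mathcal C$ for each element of $\operatorname{supp}\Phi$, we obtain
$$W_1(g_1g_2)=\sum_l w_l\,\xi_l(g_1)\xi'_l(g_2)\qquad(g_1,g_2\in\operatorname{supp}\Phi),\tag{3.3}$$
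with $|\xi_l|,|\xi_l'|\le1$ and $\sum_l|w_l|\ll1$.

*Step 5: unfolding.* Let $\mathcal F_0$ be a fundamental domain for $\Gamma\backslash G$ inside a Siegel set. Write $W=W_1\Omega$ and substitute $g_1=xg$, with $x\in\Gamma$ and $g\in\mathcal F_0$. This gives
$$\sum_\gamma W(\gamma)\phi(\gamma)=\int_{\mathcal F_0}\sum_{x,y\in\Gamma}\Phi(xg)\Phi(g^{-1}y)W_1(xy)\phi(xy)\,dg .$$

By reduction theory, $\mathcal F_0$ is covered by sets of measure $\ll\delta(s)$ on which $s^{-1}g$ is bounded. Here $s$ runs over the matrices as above for which every $s_j/s_{j+1}$ is a power of $2$.

On such a set, nonzero terms have $\|xs\|\ll U$ and $\|s^{-1}y\|\ll U$, so $x\in\mathcal X$ and $y\in\mathcal Y$. By (3.3), the inner sum is $\ll\mathcal B_s(\phi)$. Finally, $\mathcal X$ and $\mathcal Y$ are both nonempty only if $U^{-1}\ll s_j\ll U$ for all $j$. This leaves $O((\log T)^{n-1})$ values of $s$. ∎

## 4. Bilinear estimates

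Fix $s$ with $\mathcal X,\mathcal Y$ nonempty, so that $1\le X_j,Y_j\ll T$. Write $\delta=\delta(s)$.

**Lemma 4.1.** *We have*
$$\prod_{i\le j}\max\big(s_is_j,(s_is_j)^{-1}\big)\le\delta^{-2},\qquad\prod_j\max(s_j,s_j^{-1})^n\le\delta^{-2}.$$

*Proof.* Put $u_j=\log s_j$, so that $\sum u_j=0$. The second inequality follows from $n|u_j|\le\sum_i|u_i-u_j|$.

The first says that $\sum_{i\le j}|u_i+u_j|\le2\sum_{i<j}(u_i-u_j)$. The left side is convex and homogeneous, and the right side is linear. So it suffices to check the extreme rays of the cone of decreasing $u$. These have $r$ entries equal to $n-r$, followed by $n-r$ entries equal to $-r$, where $1\le r<n$. By symmetry we may assume $r\le n/2$.

The numbers $u_i+u_j$ sum to zero, so the left side is twice the contribution of the negative ones. It equals $2r(n-r)(n-r+1)$, while the right side equals $2r(n-r)n$. ∎

For $x\in\mathcal X$, let $x^\flat$ be $x$ with its last column deleted. For $y\in\mathcal Y$, let $y^\flat$ be $y$ with its first row deleted.

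**Lemma 4.2.** *We have $\#\mathcal X,\#\mathcal Y\ll U^d$. Suppose further that $\mathcal X,\mathcal Y$ are partitioned into cells $[x],[y]$, and that*
$$\phi(xy)=M([x],[y])\;e\Big(\sum_l\psi_l(x)\psi'_l(y)\Big),$$
*where the sum has $O(1)$ terms and $\psi_l,\psi_l'\ll1$. Suppose that $x^\flat$ takes at most $\pi_X(X_1\cdots X_{n-1})^n$ values on each cell, and that $y^\flat$ takes at most $\pi_Y(Y_2\cdots Y_n)^n$ values on each cell. Then*
$$\mathcal B_s(\phi)\ll T^{d+\varepsilon}\|M\|_{\rm op}(\pi_X\pi_Y)^{1/2}.$$

*Proof.* Let $\operatorname{cov}(x)\ge1$ be the covolume of the lattice spanned by the columns of $x^\flat$. Split $\mathcal X$ into $O(\log T)$ sets $\mathcal X_\vartheta$, with $\vartheta=1,\frac12,\frac14,\dots$, according to
$$\vartheta/2<\frac{\operatorname{cov}(x)}{X_1\cdots X_{n-1}}\le\vartheta .$$

Let $\mathcal O$ be a small fixed neighbourhood of $1$ in $G$. The sets $\mathcal Oxs$ with $x\in\mathcal X_\vartheta$ are disjoint. In the coordinates (2.1), they lie in the region
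$$t_{ij}\ll U,\qquad\prod_{j<n}t_{jj}\ll\vartheta U^{n-1}.$$
Integrating first over $t_{n-1,n-1}$ shows that this region has measure $\ll\vartheta U^d$. Hence $\#\mathcal X_\vartheta\ll\vartheta U^d$, and so $\#\mathcal X\ll U^d$.

Given $x^\flat$, the last column of $x$ lies in a single coset of the lattice spanned by $x^\flat$. That lattice has a basis of vectors of length at most $X_n$. So the number of choices for the last column is
$$\ll\frac{X_n^{n-1}}{\operatorname{cov}(x)}\ll\frac{\vartheta^{-1}U^d}{(X_1\cdots X_{n-1})^n}.$$
Each cell therefore contains $\ll\vartheta^{-1}\pi_XU^d$ elements of $\mathcal X_\vartheta$, and
$$\sum_{\text{cells}}\#(\text{cell}\cap\mathcal X_\vartheta)^2\ll\vartheta U^d\cdot\vartheta^{-1}\pi_XU^d=\pi_XT^d.$$
Transposing and reversing the order of the indices gives the same statements for $\mathcal Y$.

Expand each $e(\psi_l\psi_l')$ in its power series and absorb the powers into $c_x$ and $c_y'$. This removes the exponential at bounded cost. On each $\mathcal X_\vartheta\times\mathcal Y_{\vartheta'}$, sum the coefficients over cells and apply the definition of the operator norm. ∎

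From now on $\phi=e(\alpha F)$.

### Case (A)

The next lemma is a classical discriminant-group argument.

**Lemma 4.3.** *Let $A'$ be a positive definite integer matrix of size $n-1$ and determinant $D$. The number of matrices $x^\flat$ with $x\in\Gamma$ and $(x^\flat)^\top Px^\flat=A'$ is $O_{P,\varepsilon}(D^\varepsilon)$.*

*Proof.* Write
$$x^\top Px=\begin{pmatrix}A'&v\\v^\top&c\end{pmatrix},\qquad p=\det P=D\,(c-v^\top A'^{-1}v).$$
The vector $v$ determines $c$. It therefore determines $x$ up to the finite group of integral automorphisms of $P$.

By changing the last column of $x$, we may put $v$ in a fixed set of representatives of $\mathcal A=\mathbb Z^{n-1}/A'\mathbb Z^{n-1}$, a group of order $D$. So it suffices to count the $v\in\mathcal A$ with
$$v^\top A'^{-1}v\equiv-p/D\pmod1 .$$

Let $v_0$ be one solution, of order $m$. Then $mp/D\in\mathbb Z$, so the index of $\langle v_0\rangle$ in $\mathcal A$ divides $p$. Every solution therefore satisfies $pv=tv_0$ for some $t$ modulo $D$, and then $pt^2\equiv p^3\pmod D$. This congruence has $O_{p,\varepsilon}(D^\varepsilon)$ solutions $t$. Each $t$ gives at most $p^{n-1}$ values of $v$. ∎

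**Proposition 4.4.** *In case (A), $S(\alpha)\ll T^{d+\varepsilon}H^{-n(n-3)/4}$.*

*Proof.* Put $A=x^\top Px$ and $B=yRy^\top$. Then
$$F(xy)=\sum_{i\le j}\epsilon_{ij}A_{ij}B_{ij},\qquad\epsilon_{ii}=1,\quad\epsilon_{ij}=2\ \ (i<j).$$
Write
$$A_{ij}=\frac{X_iX_j}{\lambda}(u_{ij}+\tilde u_{ij}),\qquad B_{ij}=\frac{Y_iY_j}{\lambda}(v_{ij}+\tilde v_{ij}),$$
with integers $u_{ij},v_{ij}\ll\lambda$ and with $\tilde u_{ij},\tilde v_{ij}\in[0,1)$. Define the cells by the labels $(A\bmod q,\,u)$ and $(B\bmod q,\,v)$.

Put $\theta=\beta C^4T^2/\lambda^2$. Then $\theta\ll1/\lambda$, and $|\theta|\asymp1/\lambda$ if $\lambda\ge2$. The difference $\beta A_{ij}B_{ij}-\theta u_{ij}v_{ij}$ is a sum of three products of a bounded function of $x$ and a bounded function of $y$.

So Lemma 4.2 applies with $M$ equal to the tensor product, over $i\le j$, of the matrices
$$\big(e(\epsilon_{ij}amm'/q)\big)_{m,m'\bmod q}\qquad\text{and}\qquad\big(e(\epsilon_{ij}\theta uv)\big)_{u,v\ll\lambda}.$$
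The first has norm at most $(2q)^{1/2}$, by orthogonality. The second has norm $\ll\lambda^{1/2}$. This is trivial for $\lambda<2$. For $\lambda\ge2$ it is the large sieve inequality, since the points $\epsilon_{ij}\theta u$ fall into $O(1)$ sets that are $\gg1/\lambda$-separated modulo $1$. Thus
$$\|M\|_{\rm op}\ll H^{n(n+1)/4}.$$

On a cell, the Gram matrix of $x^\flat$ takes at most $\prod_{i\le j<n}(1+X_iX_j/H)$ values. This product has $d/2$ factors, and $\prod_{i\le j<n}X_iX_j=(X_1\cdots X_{n-1})^n$. Since $H\le2T$, Lemma 4.3 allows us to take
$$\pi_X\ll T^\varepsilon\prod_{i\le j<n}\Big(\frac1H+\frac{s_is_j}{T}\Big)\ll T^\varepsilon H^{-d/2}\prod_{i\le j}\max(1,s_is_j).$$
The same bound holds for $\pi_Y$ with $s$ replaced by $s^{-1}$. By Lemma 4.1, $(\pi_X\pi_Y)^{1/2}\ll T^\varepsilon H^{-d/2}\delta^{-1}$. Hence
$$\delta\,\mathcal B_s(\phi)\ll T^{d+\varepsilon}H^{n(n+1)/4-n(n-1)/2},$$
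and Proposition 3.1 finishes the proof. ∎

### Cases (B) and (C)

For $V\ge1$, let $\mathcal N(\alpha,V)$ be $V^{-n^2}$ times the supremum of the operator norms of the matrices $(e(\alpha F(xy)))_{x,y}$. Here $x$ and $y$ run over the integer matrices in two arbitrary axis-parallel boxes with sides at most $V$.

A matrix made of $N_1\times N_2$ blocks has norm at most $(N_1N_2)^{1/2}$ times the largest norm of a block. In particular, changing $V$ by a bounded factor changes $\mathcal N$ by a bounded factor. Put
$$\kappa=\frac{n^2}{k\,2^{2k+4}}.$$

**Lemma 4.5.** *Let $F$ be nonsingular. Then $\mathcal N(\alpha,V)\ll V^{-\kappa}$ in each of the following situations:*

1. *$F$ is integral and $q'+V^{2k}\|q'\alpha\|_{\mathbb Z}\ge V$ for every integer $q'\ge1$;*
2. *$|\alpha|\asymp V^{1-2k}$.*

*Proof.* Consider the form
$$\mathcal F=F(xy)-F(x'y)-F(xy')+F(x'y')$$
of degree $2k$ in $4n^2$ variables. Put $\ell=2k-1$ and
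$$\Psi_j(v_1,\dots,v_\ell)=\partial_{v_1}\cdots\partial_{v_\ell}\partial_j\mathcal F\qquad(1\le j\le4n^2).$$

We first show that the complex zero set of the $\Psi_j$ has codimension at least $n^2/4$. Restrict to the linear subspace $v_1=\dots=v_\ell$, and within it to $x'=y'=0$. The codimension of a cone cannot increase under restriction to a linear subspace. The restricted equations include
$$x^\top\nabla F(xy)=0.$$
Matrices $x$ of corank $j$ have codimension $j^2$. For such an $x$, the equation confines $\nabla F(xy)$ to a space of dimension $jn$. Since $\nabla F$ is a finite map, $xy$ lies in a variety of dimension at most $jn$. Hence $y$ lies in one of dimension at most $2jn$. The codimension is therefore at least
$$\min_j\big(j^2+\max(0,n^2-2jn)\big)\ge n^2/4 .$$

Next, $\|M\|_{\rm op}^4\le\operatorname{tr}((MM^*)^2)$ for any matrix $M$. For our matrices, this trace is the sum of $e(\alpha\mathcal F)$ over a box with sides at most $V$. Weyl differencing and Davenport's shrinking lemma [B, §2] give, for $0<Z\le V$,
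$$\mathcal N(\alpha,V)^{2^{\ell+2}}\ll V^\varepsilon Z^{-4n^2\ell}\,\#\big\{v\in\mathbb Z^{4n^2\ell}:|v|_\infty\le Z,\ \|\alpha\Psi_j(v)\|_{\mathbb Z}<Z^\ell V^{-2k}\ \text{for all }j\big\}.\tag{4.1}$$
This holds for real coefficients. It is uniform in the position of the box, because differencing removes terms of lower degree.

In situation 1, take $Z=cV^{1/\ell}$ with $c$ small. Suppose a counted $v$ had $q'=|\Psi_j(v)|\ne0$. Then $q'+V^{2k}\|q'\alpha\|_{\mathbb Z}\ll c^\ell V$, contrary to the hypothesis. So every counted $v$ lies in the zero set of the $\Psi_j$, and the right side of (4.1) is $\ll V^{-n^2/(4\ell)+\varepsilon}$.

In situation 2, we may assume $V$ is large. Decrease $V$ by a constant factor so that $|\alpha\Psi_j(v)|\le1/2$ for $|v|_\infty\le V$, and take $Z=V$. Every counted $v$ satisfies $\Psi_j(v)\ll V^{\ell-1}$ for all $j$, and this persists on the unit cube about $v$. After rescaling, the right side of (4.1) is
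$$\ll V^\varepsilon\operatorname{meas}\{|v|_\infty\le2:\max_j|\Psi_j(v)|\ll1/V\}.$$

By [dFEM, Theorem 0.2], an ideal generated by forms of degree $\ell$ whose zero set has codimension at least $r$ has log canonical threshold at least $r/\ell$. Pulling back by a log resolution defined over $\mathbb R$ shows that $(\max_j|\Psi_j|)^{-t}$ is locally integrable on real space for every $t$ below this threshold. By Chebyshev's inequality, the right side of (4.1) is again $\ll V^{-n^2/(4\ell)+\varepsilon}$.

Since $n^2/(\ell\,2^{\ell+4})>\kappa$, the lemma follows. ∎

**Proposition 4.6.** *In case (B), $S(\alpha)\ll T^{d+\varepsilon}H^{-(\kappa-n)/k}$. In case (C), for $|\alpha|\le1$,*
$$S(\alpha)\ll T^{d+\varepsilon}\big(\lambda^{n-\kappa}+T^{n/2}|\alpha|^{\kappa/(2k)}\big).$$

*Proof.* Suppose first that $H\le U$. Write
$$xs=\frac{CU}\lambda(u+\tilde u),\qquad s^{-1}y=\frac{CU}\lambda(v+\tilde v),$$
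where $u,v$ are integer matrices and $\tilde u,\tilde v$ have entries in $[0,1)$. Define the cells by the labels $(x\bmod q,\,u)$ and $(y\bmod q,\,v)$.

Put $\theta=\beta(C^2T)^k\lambda^{-2k}$. Then $\theta\ll\lambda^{1-2k}$, and $|\theta|\asymp\lambda^{1-2k}$ if $\lambda\ge2$. We have $\beta F(xy)=\theta F((u+\tilde u)(v+\tilde v))$. After subtracting $\theta F(uv)$, every remaining monomial has degree at most $2k-1$ in the entries of $u,v$, which are $O(\lambda)$. Each such monomial is thus a product of a bounded function of $x$ and a bounded function of $y$.

So Lemma 4.2 applies with $M=(e(aF(xy)/q))\otimes(e(\theta F(uv)))$. Apply Lemma 4.5(1) to the first factor. Apply Lemma 4.5(2) to the second, or the trivial bound if $\lambda<2$. This gives
$$\|M\|_{\rm op}\ll H^{n^2}\mathcal N(a/q,q)\,\mathcal N(\theta,\lambda)\ll H^{n^2-\kappa}.$$
We may take
$$\pi_X=\prod_{j<n}(H^{-1}+X_j^{-1})^n\ll H^{-d}\prod_j\max(1,s_j)^n,$$
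and similarly for $\pi_Y$. By Lemma 4.1,
$$\delta\,\mathcal B_s(\phi)\ll T^{d+\varepsilon}H^{n-\kappa}.$$

Now suppose that $H>U$. For $1\le V\le U$, the set $\mathcal X$ is covered by $\ll(U/V)^{n^2}\prod_j\max(1,s_j^{-1})^n$ cubes of side $V$, and similarly for $\mathcal Y$. By Lemma 4.1, the matrix $(\phi(xy))$ on $\mathcal X\times\mathcal Y$ has norm $\ll U^{n^2}\delta^{-1}\mathcal N(\alpha,V)$. Since $\#\mathcal X,\#\mathcal Y\ll U^d$, we obtain
$$\delta\,\mathcal B_s(\phi)\ll T^dU^n\mathcal N(\alpha,V).$$

In case (B), take $V=U$, apply Lemma 4.5(1), and use $H\le2U^k$. In case (C), we have $|\alpha|\gg U^{1-2k}$. Take $V=\min(U,|\alpha|^{-1/(2k-1)})$ and apply Lemma 4.5(2). Proposition 3.1 completes the proof. ∎

### Removing the factor $T^\varepsilon$

**Corollary 4.7.** *In cases (A) and (B), $S(\alpha)\ll T^dH^{-9/4}$. Also $\mathfrak s(a/q)\ll q^{-9/4}$ whenever $(a,q)=1$.*

*Proof.* Propositions 4.4 and 4.6 give $S(\alpha)\ll T^{d+\varepsilon}H^{-5/2}$. In case (A) this uses $n\ge5$. The first assertion follows when $H\ge T^{1/(4n^2)}$.

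When $H\le T^{1/(4n^2)}$, the error in (2.3) is $O(T^{d-1})$. For $q\ge2$, take $\alpha=a/q$ and $T=q^{4n^2}$, so that $H=q$ and both estimates apply. Using a fixed weight with $\int f\,d\mu_\infty=1$, we obtain $\mathfrak s(a/q)\ll q^{-9/4}$.

This bound, together with (2.3) and (2.4) for $j=3$, proves the first assertion when $H\le T^{1/(4n^2)}$. ∎

## 5. Frequencies near zero

In cases (A) and (B), put $\Lambda=1/2$ and
$$\mathfrak M=\{|\alpha|\le\Lambda:H(\alpha)=1+T^k|\alpha|\}.$$
In case (C), put $\Lambda=T^{-C_k/n}$ and $\mathfrak M=[-\Lambda,\Lambda]$. On $\mathfrak M$ we may take $a=0$, $q=1$ and $H=\lambda=1+T^k|\alpha|$.

**Proposition 5.1.** *In case (A), assume $f=w\circ F$ with $w\in C_c^\infty(\mathbb R)$. Then in all three cases,*
$$S(\alpha)-I(\alpha)\ll T^{d-k-1/12+\varepsilon}\qquad(\alpha\in\mathfrak M).$$

*Proof in cases (B) and (C).* If $\lambda\le T^{1/(16n)}$, then (2.3) gives the bound $T^{d-n/4+\varepsilon}$. Otherwise use Proposition 4.6 and (2.4), noting that $|\alpha|^{\kappa/(2k)}\le T^{-n}$ in case (C). They give
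$$S(\alpha)\ll T^{d+\varepsilon}\big(T^{-(\kappa-n)/(16kn)}+T^{-n/2}\big),\qquad I(\alpha)\ll T^{d-(d/k-2)/(16n)}.$$
All these savings exceed $k+1$ once $n\ge n_0(k)$.

*Proof in case (A).* If $\lambda\ge T^{5/6}$, then Proposition 4.4 and (2.4) show that both $S(\alpha)$ and $I(\alpha)$ are $\ll T^{d-25/12+\varepsilon}$. Assume from now on that $\lambda\le T^{5/6}$.

Write $F(x)=c\|z^{-1}xz'\|^2$ with $z,z'\in G$ and $c>0$. Then $S(\alpha)=\sum_\gamma h(z^{-1}\gamma z')$, where
$$h(g)=\omega(\|g\|^2/T^2),\qquad\omega(y)=w(cy)\,e(c\alpha T^2y).$$
By (2.2), $\int_Gh=I(\alpha)+O(\lambda T^{d-n+\varepsilon})$, and this error is acceptable.

*Spectral input.* We use three facts recorded in [BL, §2].

1. The pre-trace formula reads
$$\sum_\gamma h(z^{-1}\gamma z')=\int\tilde h(\nu_\varpi)\,\varpi(z)\overline{\varpi(z')}\,d\varpi .$$
Here $\tilde h$ is the spherical transform, and $\nu_\varpi\in\mathbb C^n$ has coordinate sum $0$. The constant function contributes $\int_Gh$.

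2. The part of the spectrum with $\operatorname{Im}\nu_\varpi=\tau+O(1)$ satisfies $\int|\varpi(z)|^2d\varpi\ll_z\prod_{i<j}(1+|\tau_i-\tau_j|)$. This is [BL, Lemma 1].

3. By the Mœglin–Waldspurger classification and the Jacquet–Shalika bound, $\nu_\varpi$ is a union of blocks $\{\nu_i'+\frac{l-1}2-j\}_{i,\,0\le j<l}$. In each block the multiset $\{\nu_i'\}$ is stable under $\nu'\mapsto-\overline{\nu'}$, and $|\operatorname{Re}\nu_i'|\le1/2$. The value $l=n$ occurs only for the constant function.

By the third fact, each nonconstant $\varpi$ can be assigned an integer $r$, with $1\le r\le n-1$, such that
$$\max_j|\operatorname{Re}\nu_j|\le\frac{r-1}2\quad\text{and at least $r$ of the numbers $\tau_j=\operatorname{Im}\nu_j$ coincide.}\tag{5.1}$$
Indeed, take a block and an index $i$ at which the maximum is attained. If $\operatorname{Re}\nu_i'=0$, take $r=l$. Otherwise $2l$ imaginary parts coincide and the maximum is at most $l/2$, so we may take $r=l+1$.

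*The spherical transform.* Let $\omega^*(\zeta)=\int_0^\infty\omega(y)y^{\zeta-1}dy$. For $\sigma>\max_j\operatorname{Re}\nu_j$, we have
$$\tilde h(\nu)=\text{const}\cdot\int_{\operatorname{Re}\zeta=\sigma}T^{d/2+n\zeta}\,\frac{\omega^*(n\zeta/2+d/4)}{\Gamma(n\zeta/2+d/4)}\prod_{j=1}^n\Gamma\Big(\frac{\zeta-\nu_j}2\Big)\,d\zeta,$$
where $\Gamma(\cdot)$ is Euler's function. For $\omega=1_{[0,y]}$ this is the formula in the proof of [BL, Lemma 3]. The general case follows by integrating against $-\omega'(y)\,dy$.

Take $\sigma=(r-1)/2+\varepsilon$ and $\zeta=\sigma+it$. The second derivative test gives $\omega^*(n\zeta/2+d/4)\ll(1+|t|)^{-1/2}$. Integration by parts gives the bound $\ll_J(1+|t|/\lambda)^{-J}$ for every $J$. Combine these two bounds and apply Stirling's formula. Apart from the power of $T$, the integrand is
$$\ll(1+|t|)^{-\frac{n\sigma}2-\frac d4+\varepsilon}\Big(1+\frac{|t|}\lambda\Big)^{-J}\prod_j(1+|t-\tau_j|)^{\frac{\sigma-\operatorname{Re}\nu_j-1}2}\exp\Big(-\frac\pi4\Big(\sum_j|t-\tau_j|-n|t|\Big)\Big).$$

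By symmetry it suffices to treat $t\ge0$. Put $\tau_+=\max_j\tau_j$ and $L=1+\max_j|\tau_j|\asymp1+\tau_+$. For $t\ge\tau_+$ we have $0\le t-\tau_j\le nt$ for all $j$, and $t-\tau_j\ge t$ for at least one $j$. The last display is then
$$\ll(1+t)^{-d/4-1/2+\varepsilon}(1+t/\lambda)^{-J}(1+t-\tau_+)^{-(n-1)/2},$$
and the final factor is integrable.

For $0\le t\le\tau_+$, the exponential is at most $e^{-\pi(\tau_+-t)/2}$. The other factors differ from their values at $\tau_+$ by at most a fixed power of $1+\tau_+-t$. Altogether,
$$\tilde h(\nu)\ll T^{d-n(n-r)/2+\varepsilon}L^{-d/4-1/2+\varepsilon}(1+L/\lambda)^{-J}.$$

*The spectral sum.* The vectors $\tau$ allowed by (5.1) lie in finitely many subspaces of dimension $n-r$. By the second fact, those of size $O(L)$ carry spectral mass $\ll L^{\,n-r+d/2-r(r-1)/2}$. Apply the Cauchy–Schwarz inequality and sum over dyadic $L$. This gives
$$S(\alpha)-\int_Gh\ll\sum_{r=1}^{n-1}T^{d-n(n-r)/2+\varepsilon}\lambda^{\max(e_r,0)},\qquad e_r=\frac{n^2+3n-2}4-\frac{r(r+1)}2 .$$

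It remains to check that
$$\frac{n(n-r)}2-\frac56\max(e_r,0)\ge\frac{25}{12}.$$
For $n=5$ and $r=1,2,3,4$, the values are $\frac{35}{12},\frac{25}{12},\frac{25}{12},\frac52$. For $n\ge6$ we have $n(n-r)/2\ge3$, and minimizing over real $r$ gives
$$\frac{n(n-r)}2-\frac56e_r\ge\frac{17n^2}{120}-\frac{3n}8+\frac5{16}>3.\qquad∎$$

## 6. Proofs of the theorems

### Theorems 1 and 3

In case (A), take $f=w\circ F$ with $w\ge0$ and $w=1$ on $[0,1]$. In the other cases, by linearity, we may assume that $f\ge0$ and $\int f\,d\mu_\infty>0$. The unweighted count follows by taking $f=1$ on $\{F\le1\}$.

By Proposition 5.1,
$$c_T:=S(0)/I(0)=1+O(T^{-k-1/12+\varepsilon}).$$
The functions $S$ and $c_TI$ are the Fourier transforms of two positive measures on $\mathbb R$ of equal mass. The first puts mass $f(\gamma/T)$ at $F(\gamma)$ for each $\gamma$. The second has density $c_TT^{d-k}\rho_f(y/T^k)\ll T^{d-k}$. Esseen's smoothing inequality [Fe, §XVI.3] therefore gives
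$$\sum_{F(\gamma)\le T^k}f(\gamma/T)-c_TT^d\int_{F\le1}f\,d\mu_\infty\ll\frac{T^{d-k}}\Lambda+\int_{-\Lambda}^\Lambda|S(\alpha)-c_TI(\alpha)|\,\frac{d\alpha}{|\alpha|}.$$
We show that the integral is $O(T^{d-k})$.

On $|\alpha|\le T^{-2k}$, this follows from $S(\alpha)-c_TI(\alpha)\ll|\alpha|T^{d+k}$. On the rest of $\mathfrak M$, it follows from Proposition 5.1. This proves Theorem 3.

In cases (A) and (B), consider $\alpha\in(0,1/2]\setminus\mathfrak M$; negative $\alpha$ are symmetric. Here $q\ge2$, so $1\le a\le q$ and $\alpha\ge a/(2q)$. Since $H\le1+T^k\alpha$, Corollary 4.7 and (2.4) bound both $S(\alpha)$ and $I(\alpha)$ by $O(T^dH^{-9/4})$. These $\alpha$ contribute
$$\ll T^d\sum_{q\ge2}\sum_{a\le q}\frac qa\,q^{-9/4}\int_{\mathbb R}(1+T^k|\beta|)^{-9/4}d\beta\ll T^{d-k}\sum_{q\ge2}q^{-5/4}\log q\ll T^{d-k}.$$
This proves the upper bounds in Theorem 1.

For optimality, let $T^k$ move from an integer $N$ to $N+\frac12$. The count does not change, while the main term changes by $\asymp T^{d-k}$. So the remainder is not $o(T^{d-k})$. For the Frobenius norm, this lower bound is the one in [CDK]. ∎

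### Theorem 2

Take $T=N^{1/k}$, with $N$ large. The sum over $F(\gamma)=N$ equals $\int_0^1S(\alpha)e(-N\alpha)\,d\alpha$.

Put $Q=T^{1/(10n^2)}$. The major arcs are the disjoint intervals $|\alpha-a/q|\le QT^{-k}$ modulo $1$, with $q\le Q$ and $(a,q)=1$. Off these arcs $H\ge Q$. By Corollary 4.7, their complement contributes
$$\ll T^dQ^{-1/8}\int_0^1H^{-17/8}d\alpha\ll T^{d-k}Q^{-1/8}.$$

On the major arcs, insert (2.3). The total error is
$$\ll Q^{8n^2+3}T^{d-k-n/2+\varepsilon}\ll T^{d-k-1}.$$
By (2.4) and $\mathfrak s(a/q)\ll q^{-9/4}$, we may complete the integral over $\beta$ and the sum over $q$ at a cost of $O(T^{d-k}Q^{-1/4})$. Fourier inversion gives
$$\int_{\mathbb R}I(\beta)e(-N\beta)\,d\beta=T^{d-k}\rho_f(1)=T^{d-k}\int f\,d\mu_F .$$
This proves the asymptotic formula with
$$\mathfrak S(N)=\sum_{q\ge1}\ \sum_{\substack{a\bmod q\\(a,q)=1}}\mathfrak s(a/q)\,e(-aN/q).$$
The series converges absolutely. By the Chinese remainder theorem, it is the product of the factors
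$$\mathfrak S_p(N)=\lim_{j\to\infty}p^j\operatorname{vol}\{g\in SL_n(\mathbb Z_p):F(g)\equiv N\bmod p^j\}=1+O(p^{-5/4}),$$
where $\operatorname{vol}$ is the Haar probability measure. The limit is uniform in $N\in\mathbb Z_p$, so $\mathfrak S_p$ is continuous on $\mathbb Z_p$.

Finally, let $F=\|\cdot\|^2$ and $N\in\mathbb Z_p$. By Lagrange's theorem and compactness, $N-n-1$ is a sum of four squares in $\mathbb Z_p$. Hence there is an upper unipotent $g\in SL_n(\mathbb Z_p)$ with $g_{12}=1$ and $F(g)=N$. At this point, the derivative of $F$ along the coordinate $g_{12}$ is $2\ne0$. By the implicit function theorem, $\mathfrak S_p(N)>0$.

By compactness, each $\mathfrak S_p$ has a positive minimum on $\mathbb Z_p$. Together with $\mathfrak S_p=1+O(p^{-5/4})$, this gives $\mathfrak S(N)\asymp1$. Equidistribution follows by approximating continuous functions uniformly by smooth ones. ∎

## References

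[B] B. J. Birch, *Forms in many variables*, Proc. Roy. Soc. London Ser. A 265 (1962).

[BK] J. Bourgain and A. Kontorovich, *On Zaremba's conjecture*, Ann. of Math. 180 (2014).

[BL] V. Blomer and C. Lutsko, *Hyperbolic lattice point counting in unbounded rank*, J. reine angew. Math. (2024); arXiv:2309.00522.

[CDK] D. Chatzakos, P. Dimakis and C. Katsivelos, *Pointwise improvement of the error term in the higher rank hyperbolic lattice counting problem*, arXiv:2610.16668 (2026).

[dFEM] T. de Fernex, L. Ein and M. Mustață, *Bounds for log canonical thresholds with applications to birational rigidity*, Math. Res. Lett. 10 (2003); arXiv:math/0212211.

[DRS] W. Duke, Z. Rudnick and P. Sarnak, *Density of integer points on affine homogeneous varieties*, Duke Math. J. 71 (1993).

[Fe] W. Feller, *An Introduction to Probability Theory and Its Applications*, vol. II, 2nd ed., Wiley, 1971.

[GN] A. Gorodnik and A. Nevo, *Counting lattice points*, J. reine angew. Math. 663 (2012).

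[GNY] A. Gorodnik, A. Nevo and G. Yehoshua, *Counting lattice points in norm balls on higher rank simple Lie groups*, Math. Res. Lett. 24 (2017).

[M] F. Maucourant, *Homogeneous asymptotic limits of Haar measures of semisimple linear groups and their lattices*, Duke Math. J. 136 (2007); arXiv:math/0512240.

[O] H. Oh, *Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants*, Duke Math. J. 113 (2002).
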